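\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{klem}[thm]{Key Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\K}{\mathbb K}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathrm H}
\newcommand{\Hb}{\mathrm H_{\mathrm b}}
\newcommand{\Hc}{\mathrm H_{\mathrm c}}
\newcommand{\Hcb}{\mathrm H_{\mathrm{cb}}}
\newcommand{\bl}{\boldsymbol\ell}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\OO}{\mathrm O}
\newcommand{\UU}{\mathrm U}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dep}{dep}

\begin{document}
\title[Classical groups of finite rank made discrete]{Homology and bounded cohomology of infinite-dimensional classical groups of finite rank}
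\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the groups $\OO^+(p,\infty)$, $\UU(p,\infty)$ and $\Sp(p,\infty)$, made discrete, have the integral homology of $B\mathrm{SO}(p)$, $B\UU(p)$ and $B\Sp(p)$. Thus the analogue of Milnor's isomorphism conjecture holds for them, even with integer coefficients. We identify their bounded cohomology with the continuous bounded cohomology of finite-dimensional Lie groups, and for $p=1$ we compute it in all degrees. In particular, the isometry group of infinite-dimensional real hyperbolic space is acyclic and boundedly acyclic. The proofs rest on a criterion for comparing a complex with its discretization, which we apply to complexes of Gram matrices.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of results}
Let $\K\in\{\R,\mathbb C,\mathbb H\}$ and $p\geq1$. For $1\le n\leq\infty$ let $\cH_n$ be the separable Hilbert space of dimension $n$ over $\K$, and equip $V_n=\K^p\oplus\cH_n$ with the Hermitian form
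\[
h\big((a,z),(a',z')\big)=\langle a,a'\rangle-\langle z,z'\rangle .
\]
We denote by $G_n$ the group of bounded invertible operators that preserve $h$ and, if $\K=\R$, the orientation of positive $p$-planes. So $G_n$ is $\OO^+(p,n)$, $\UU(p,n)$ or $\Sp(p,n)$. Correspondingly, we let $L$ be $\mathrm{SO}(p)$, $\UU(p)$ or $\Sp(p)$. The group $G:=G_\infty$ acts transitively on an infinite-dimensional symmetric space of rank $p$; see \cite{DLP} for background. We give $G$ the norm topology, and we write $G^\delta$ for the underlying discrete group. Our first main result determines its homology.

\begin{thm}\label{thm:hom}
For all $\K$ and $p$, the map $BG^\delta\to BG$ induces an isomorphism in integral homology. Consequently $\HH_\bullet(G^\delta;\Z)\cong\HH_\bullet(BL;\Z)$.
\end{thm}

For finite-dimensional Lie groups, Milnor's isomorphism conjecture \cite{Milnor} predicts such an isomorphism with finite coefficients. With integer coefficients it fails already for the circle. For the unitary group of $\cH_\infty$, which corresponds to $p=0$, the integral statement follows from theorems of Kuiper \cite{Kuiper} and de la Harpe--McDuff \cite{HM}, and both sides are trivial. The closest result for indefinite forms that we know of is due to B\"okstedt, Brun and Dupont \cite{BBD}: the inclusion $\OO(n)^\delta\to\OO^+(1,n)^\delta$ is a homology isomorphism in degrees below $n$.

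Our second main result concerns bounded cohomology with real coefficients.

\begin{thm}\label{thm:bounded}
If $p=1$, then the comparison map $\Hb^\bullet(G^\delta)\to\HH^\bullet(G^\delta;\R)$ is an isomorphism. Hence there are isomorphisms of graded algebras
\[
\Hb^\bullet(\OO^+(1,\infty)^\delta)\cong\R,\qquad
\Hb^\bullet(\UU(1,\infty)^\delta)\cong\R[\kappa],\qquad
\Hb^\bullet(\Sp(1,\infty)^\delta)\cong\R[\eta],
\]
where $\deg\kappa=2$ and $\deg\eta=4$.
\end{thm}

Here $\OO^+(1,\infty)$ is the isometry group of infinite-dimensional real hyperbolic space. Dividing by the centre does not change bounded cohomology, so the formulas also hold for $\mathrm{PU}(1,\infty)$ and $\mathrm{PSp}(1,\infty)$. Few groups have bounded cohomology that is non-trivial and completely known. The basic example is $\mathrm{Homeo}_+(S^1)$, treated by Monod and Nariman \cite{MN}.

Duchesne, L\'ecureux and Pozzetti introduced a bounded K\"ahler class for $\UU(p,\infty)$ and $\OO^+(2,\infty)$ in order to study maximal representations. They point out in \cite[Sec.~5]{DLP} that little is known about the passage from continuous to discrete (bounded) cohomology. The following result describes the discrete theories of $G$ in terms of continuous ones, in every rank.

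\begin{thm}\label{thm:cont}
Let $q\geq0$ and $p(q+1)\leq n<\infty$. There are isomorphisms
\[
\Hb^q(G^\delta)\cong\Hcb^q(G_n)\qquad\text{and}\qquad \HH^q(G^\delta;\R)\cong\Hc^q(G_n)
\]
which intertwine the comparison maps. Every (bounded) real cohomology class of $G^\delta$ is represented by a continuous (bounded) cocycle on $G$.
\end{thm}

Theorem~\ref{thm:bounded} follows at once from Theorems~\ref{thm:hom} and~\ref{thm:cont} together with the following finite-dimensional statement.

\begin{prop}\label{prop:rankone}
If $p=1$ and $2\leq n<\infty$, then $\Hcb^\bullet(G_n)\to\Hc^\bullet(G_n)$ is an isomorphism.
\end{prop}

This is a case of Monod's problem \cite[Problem~A]{MonodICM}. The injectivity results that we have found in the literature concern degrees at most four \cite{BM,HO,BS}, so we give a full proof.

For connected semisimple Lie groups with finite centre, the comparison map is injective in degree two by Burger--Monod \cite{BM}, and surjective in all degrees by Kupers--Rudenko--Sierra \cite{KRS1}. Both statements pass to finite-index overgroups and to extensions with compact kernel, hence to $G_n$ for $2\le n<\infty$. We obtain:

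\begin{cor}
For all $\K$ and $p$, every real cohomology class of $G^\delta$ is bounded, and $\Hb^2(G^\delta)\cong\HH^2(BL;\R)$. In particular, the bounded K\"ahler class spans the second bounded cohomology of $\UU(p,\infty)^\delta$ and of $\OO^+(2,\infty)^\delta$.
\end{cor}

\subsection{Quillen's method and Gram complexes}
We let $G$ act on tuples of positive $p$-frames. The stabilizers are unitary groups of Hilbert spaces, which are acyclic and boundedly acyclic. The double complex of Quillen's stability method, whose bounded version appears in \cite{MonodStab,DH,MN}, therefore reduces our problems to the complex of orbits. The action is far from highly transitive, so this complex is large: its simplices are Gram matrices, with the discrete topology.

Two features make it tractable. A simplex is determined by its edges, and after a canonical deformation all edges can be perturbed independently, by an amount that depends only on the dimension. We can thus replace a continuous homotopy by finitely many discrete ones, and we can round all matrix entries to a lattice. Simplices described by their edge lengths are also used in \cite{BBD}. Here the uniformity of the allowed perturbations is what gives access to bounded cohomology.

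For Proposition~\ref{prop:rankone} we first construct a bounded primitive along each geodesic. We glue these primitives using exponential convergence of geodesics, a source of summability familiar from Mineyev's work \cite{Mineyev}. We conclude with a coarse version of the aligned chains of Bucher and Monod \cite{BuM}.

\subsection{Outlook}
For $p\geq2$ we do not determine the kernel of the comparison map in degrees above two. Theorem~\ref{thm:cont} reduces this to a question on finite-dimensional groups. The kernel may well be non-zero, as it is for $\mathrm{SL}_3(\mathbb C)$ in degree five \cite{KRS2}. Our results do not imply Milnor's conjecture for $G_n$ with $n$ finite: there the stabilizers are not acyclic, and large Gram matrices are subject to a rank condition.

\subsection{Structure of the article}
Section~\ref{sec:flex} contains the discretization criterion, and Section~\ref{sec:gram} verifies it for Gram complexes. Theorems~\ref{thm:hom} and~\ref{thm:cont} are deduced in Section~\ref{sec:groups}, and Proposition~\ref{prop:rankone} is proved in Section~\ref{sec:rankone}. Appendix~\ref{app} shows that the unitary group of $\cH_\infty$ is boundedly acyclic.

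\medskip
\noindent\textbf{Notational conventions.} We write $[k]=\{0,\dots,k\}$, and $U_n$ for the full unitary group of $\cH_n$. Scalars act on the right. A group or semi-simplicial set is \emph{acyclic} if it has the integral homology of a point, and \emph{boundedly acyclic} if it has the real bounded cohomology of a point. The homology of a semi-simplicial space $M$ is that of its fat realization. It is computed by the double complex $\Z[C(\Delta^q,M_k)]$.

\section{The discretization criterion}\label{sec:flex}

\subsection{Flexible edge complexes}
Let $E$ be a finite-dimensional real normed space with a distinguished element $\iota$. Let $E_k$ be the space of families $A=(A_{ij})_{0\leq i<j\leq k}$ in $E$, with the maximum norm. We use the convention $A_{ii}:=\iota$. For a monotone map $\theta\colon[l]\to[k]$ we set $(\theta^*A)_{ij}=A_{\theta(i)\theta(j)}$. This makes $E_\bullet$ a simplicial space.

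\begin{defn}
An \emph{edge complex} is a closed simplicial subspace $M\subset E_\bullet$. It is \emph{flexible} if there are numbers $\varepsilon_k>0$ such that the following hold for all $k$ and all $A\in M_k$.
\begin{itemize}
\item[(F1)] If $\lambda_0,\dots,\lambda_k\in\{1,\sqrt2\}$, then $(\lambda_i\lambda_jA_{ij})_{i<j}\in M_k$.
\item[(F2)] If $B\in E_k$ and $\|B_{ij}-2A_{ij}\|\leq\varepsilon_k$ for all $i<j$, then $B\in M_k$.
\end{itemize}
\end{defn}

We write $M^\delta$ for the underlying semi-simplicial set. A real cochain on $M$ is called \emph{regular} if it is Borel and bounded on bounded sets.

\begin{klem}\label{key}
Let $M$ be a flexible edge complex.
\begin{enumerate}
\item[(i)] The map $\HH_\bullet(M^\delta;\Z)\to\HH_\bullet(M;\Z)$ is an isomorphism.
\item[(ii)] The inclusion of regular cochains into all real cochains induces an isomorphism in cohomology. So does the inclusion of bounded Borel cochains into all bounded cochains.
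\end{enumerate}
\end{klem}

\subsection{Proof of the criterion}
Any map $\phi\colon E\to E$, applied to each entry with $i<j$, defines a self-map $\phi_*$ of $E_\bullet$ that commutes with the face maps. Suppose that three such maps $(\phi_0,\phi_{01},\phi_1)$ are given. For $m\in[k]$ let $s_m\colon[k+1]\to[k]$ be the monotone surjection that repeats $m$. For $A\in E_k$ define $P_mA\in E_{k+1}$ by applying to $(s_m^*A)_{ij}$ the map
\[
\phi_0\ \text{ if } j\leq m,\qquad \phi_{01}\ \text{ if } i\leq m<j,\qquad \phi_1\ \text{ if } m<i .
\]
These are the images of the simplices of the usual prism under a semi-simplicial map $E_\bullet\times\Delta^1\to E_\bullet$. Hence $\sum_m(-1)^mP_m$ is a chain homotopy between $\phi_{0*}$ and $\phi_{1*}$, which we call the \emph{prism} of the triple.

Let $W$ be the map that doubles all entries. By (F1), the prism of $(\id,\sqrt2\id,2\id)$ preserves $M$. It is a homotopy between $\id$ and $W$.

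\begin{proof}[Proof of Key Lemma~\ref{key}]
(i) Fix $q$ and consider the semi-simplicial set $M^{(q)}_k=C(\Delta^q,M_k)$. Prisms make sense here, with $E$ replaced by $C(\Delta^q,E)$. We claim that the inclusion of constants $M^\delta\to M^{(q)}$ is a homology isomorphism. It is split by evaluation at a point, so only surjectivity is in question.

Let $(c_t)_{t\in[0,1]}$ be a contraction of $\Delta^q$, with $c_0=\id$ and $c_1$ constant. Let $z$ be a $k$-cycle of $M^{(q)}$, and let $z_t$ be obtained by precomposing its simplices with $c_t$. Only finitely many simplices $A$ occur in $z$. So if $|t-t'|$ is small enough, independently of $t$, then $2A\circ c_t$ and $2A\circ c_{t'}$ are uniformly $\varepsilon_{k+1}$-close for all of them. Take
\[
\phi_0(f)=\phi_{01}(f)=2f\circ c_t,\qquad \phi_1(f)=2f\circ c_{t'} .
\]
Each $P_mA$ is then pointwise $\varepsilon_{k+1}$-close to $W(s_m^*A\circ c_t)$, so it lies in $M^{(q)}_{k+1}$ by (F2). Thus $Wz_t$ and $Wz_{t'}$ are homologous. After finitely many steps we obtain $[z]=[Wz_0]=[Wz_1]=[z_1]$. Since $z_1$ consists of constant maps, the claim follows.

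Now take homology in the variable $k$ in the double complex $\Z[C(\Delta^q,M_k)]$. By the claim, the result is the constant simplicial group $\HH_\bullet(M^\delta;\Z)$. This proves (i).

(ii) Fix a degree $q$, and let $\varepsilon=\min_{k\leq q+2}\varepsilon_k$. Choose a Borel map $r$ from $E$ to a lattice in $E$ with $\|r(v)-2v\|\leq\varepsilon$ for all $v$. By (F2), both $R:=r_*$ and the prism of $(2\id,2\id,r)$ send $M_k$ into $M$ for $k\leq q+1$. Adding the homotopy between $\id$ and $W$ and dualizing, we find an operator $T$ such that
\[
f-R^*f=\delta Tf\qquad\text{for every $q$-cocycle } f .
\]
The operator $T$ is a finite signed sum of pull-backs along Borel maps that send bounded sets to bounded sets. Hence it preserves boundedness, and it preserves regularity. The map $R$ is Borel and takes finitely many values on each bounded set. Hence $R^*$ sends \emph{every} cochain to a regular one, and it preserves boundedness.

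It follows that each cocycle $f$ is cohomologous to the regular cocycle $R^*f$. If a regular cocycle $f$ equals $\delta g$, then $R^*g+Tf$ is a regular primitive of $f$. Both assertions remain true within bounded cochains.
\end{proof}

\section{The Gram complexes}\label{sec:gram}

\subsection{Frames and their orbits}
For linear maps $x,y\colon\K^p\to V_n$, let $h(x,y)$ be the $p\times p$ matrix of the products of their columns. Let $e\colon\K^p\to V_n$ be the inclusion. Polar decomposition gives a homeomorphism
\begin{equation}\label{polar}
G_n\cong L\times U_n\times\mathrm{Hom}(\K^p,\cH_n),
\end{equation}
and the orbit $F_n:=G_ne\cong G_n/U_n$ is
\[
F_n=\big\{\big(u(I+z^*z)^{1/2},z\big)\ \big|\ u\in L,\ z\in\mathrm{Hom}(\K^p,\cH_n)\big\}.
\]
We call its elements \emph{frames}. The $h$-orthogonal complement of a frame is a Hilbert space for $-h$. In particular, $h(x,y)$ is invertible for any two frames. If $\K=\R$, then $F_n$ is one of the two components of $\{x\mid h(x,x)=I\}$, and $\det h(x,y)>0$ for $x,y\in F_n$ by connectedness.

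\begin{defn}
Let $M_k$ be the set of Hermitian matrices $A=(A_{ij})_{i,j\in[k]}$ with $p\times p$ blocks such that $A_{ii}=I$ for all $i$, and $A$ has exactly $p$ positive eigenvalues, counted with multiplicity. If $\K=\R$, we also require $\det A_{ij}>0$ for all $i,j$. We call $M$ the \emph{Gram complex}.
\end{defn}

The Gram matrix $(h(x_i,x_j))_{ij}$ of any tuple in $F_n^{k+1}$ lies in $M_k$.

\begin{lem}\label{orbits}
\begin{enumerate}
\item[(i)] The map $M_k\to L^k$ that sends $A$ to the unitary polar factors of $A_{01},\dots,A_{0k}$ is a homotopy equivalence.
\item[(ii)] If $kp\leq n\leq\infty$, then the Gram map $F_n^{k+1}\to M_k$ has a continuous section that preserves boundedness of sets. Its fibres are the $G_n$-orbits.
\item[(iii)] The stabilizer in $G$ of any tuple in $F_\infty^{k+1}$ is isomorphic to $U_\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $A$ be Hermitian with diagonal blocks $I$, and set
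\begin{equation}\label{schur}
Q_{ij}=A_{0i}^*A_{0j}-A_{ij}\qquad(1\leq i,j\leq k).
\end{equation}
Then $-Q$ is the Schur complement of $A_{00}$. So $A$ has exactly $p$ positive eigenvalues if and only if $Q\geq0$. For $A\in M_k$ we get $A_{0i}=u_i(I+Q_{ii})^{1/2}$ with $u_i\in L$.

Conversely, let $u\in L^k$ and $Q\geq0$ be arbitrary. Let $z_1,\dots,z_k\colon\K^p\to\K^{kp}$ be the block columns of $Q^{1/2}$. The frames
\[
x_0=e,\qquad x_i=\big(u_i(I+Q_{ii})^{1/2},z_i\big)
\]
have a Gram matrix with data $(u,Q)$. Hence $M_k$ is homeomorphic to the product of $L^k$ with a convex cone. This proves (i) and provides the section in (ii).

The span of a tuple of frames is non-degenerate, because the complement of $x_0$ in it is negative definite. So the linear relations between the columns of the frames are given by the kernel of the Gram matrix. Two tuples with the same Gram matrix are therefore related by an isometry between their spans. The complements of the spans are Hilbert spaces of the same dimension, so this isometry extends to $V_n$. The extension sends a frame to a frame, hence lies in $G_n$. This proves (ii). The stabilizer of a tuple is the unitary group of the complement of its span, which gives (iii).
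\end{proof}

\subsection{Flexibility}
Let $E$ be the space of $p\times p$ matrices over $\K$ with the operator norm, and let $\iota=I$. We identify $A\in M_k$ with $(A_{ij})_{i<j}\in E_k$.

\begin{prop}\label{flexible}
The Gram complex is a flexible edge complex.
\end{prop}

\begin{proof}
By Lemma~\ref{orbits}(ii), $M$ is a simplicial subspace of $E_\bullet$. The condition $Q\geq0$ in \eqref{schur} is closed. Applied with any index in place of $0$, it implies $A_{ij}^*A_{ij}\geq I$. So if $\K=\R$, the sign of $\det A_{ij}$ is locally constant on the set where $Q\geq0$. Hence $M_k$ is closed.

Let $A$ be the Gram matrix of $x_0,\dots,x_k\in F_\infty$. Choose maps $y_i\colon\K^p\to V_\infty$ that are orthogonal to all $x_j$ and satisfy $h(y_i,y_j)=-\delta_{ij}I$. For $\lambda_i\geq1$ the maps
\[
x_i'=\lambda_ix_i+\sqrt{\lambda_i^2-1}\,y_i
\]
are frames, and $h(x_i',x_j')=\lambda_i\lambda_jA_{ij}$ for $i\neq j$. This proves (F1).

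Since $A_{00}=I$, the min-max principle shows that the $p$ positive eigenvalues of $A$ are at least $1$. The others are at most $0$. The matrix $2A-I$ has diagonal blocks $I$ and off-diagonal blocks $2A_{ij}$. It has $p$ eigenvalues in $[1,\infty)$, and all others lie in $(-\infty,-1]$. A Hermitian perturbation of the off-diagonal blocks by at most $1/(k+1)$ each has operator norm less than $1$. Along the straight path to the perturbed matrix, the signature is therefore constant. If $\K=\R$, so are the signs of the determinants of the blocks. This proves (F2) with $\varepsilon_k=1/(k+1)$.
\end{proof}

\section{From Gram complexes to groups}\label{sec:groups}

\subsection{The double complex}
The following lemma is standard; for the bounded part compare \cite{MN}.

\begin{lem}\label{quillen}
Let a discrete group $\Gamma$ act on a semi-simplicial set $Y$, and suppose that all simplex stabilizers are isomorphic to a fixed group $\Lambda$.
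\begin{enumerate}
\item[(i)] If $Y$ and $\Lambda$ are acyclic, then $\HH_\bullet(\Gamma;\Z)\cong\HH_\bullet(\Gamma\backslash Y;\Z)$.
\item[(ii)] If $Y$ and $\Lambda$ are boundedly acyclic, then $\Hb^\bullet(\Gamma)\cong\Hb^\bullet(\Gamma\backslash Y)$.
\end{enumerate}
Any equivariant semi-simplicial map $\Gamma^{\bullet+1}\to Y$ induces these isomorphisms.
\end{lem}

\begin{proof}
For (ii), consider the double complex $\ell^\infty(\Gamma^{i+1}\times Y_k)^\Gamma$. By the open mapping theorem, bounded cocycles of a given positive degree on $Y$, or on $\Lambda$, have primitives whose norm is linearly controlled. For fixed $i$ the complex is an $\ell^\infty$-product of copies of $\ell^\infty(Y_\bullet)$, so it resolves $\ell^\infty(\Gamma^{i+1})^\Gamma$. For fixed $k$ it is, by Shapiro's lemma, homotopy equivalent to an $\ell^\infty$-product of copies of the bounded bar complex of $\Lambda$. So it resolves $\ell^\infty(\Gamma\backslash Y_k)$. This gives (ii). Part (i) follows in the same way from $\Z[\Gamma^{i+1}\times Y_k]_\Gamma$. The last assertion is naturality in $Y$.
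\end{proof}

The group $U_\infty^\delta$ is acyclic over each of the three fields \cite{HM}, and it is boundedly acyclic by Proposition~\ref{unitary}. The full simplex $F_\infty^{\bullet+1}$ has both properties. Let $N_kG=G\backslash G^{k+1}$ be the nerve of $G$, and define
\[
\gamma\colon NG\to M,\qquad\gamma(g_0,\dots,g_k)=\big(h(g_ie,g_je)\big)_{ij}.
\]
Lemmas~\ref{orbits} and~\ref{quillen} give:

\begin{cor}\label{gamma}
The map $\gamma\colon NG^\delta\to M^\delta$ induces isomorphisms in integral homology and in bounded cohomology.\qed
\end{cor}

\begin{proof}[Proof of Theorem~\ref{thm:hom}]
The topological group $U_\infty$ is contractible \cite{Kuiper}, so $L\to G$ is a homotopy equivalence by \eqref{polar}. Identify $N_kG$ with $G^k$ by setting $g_0=1$. The composite
\[
L^k\longrightarrow G^k\stackrel{\gamma}{\longrightarrow}M_k\longrightarrow L^k
\]
is the identity, and the outer maps are homotopy equivalences. So $\gamma\colon NG\to M$ is a homotopy equivalence in each degree, hence a homology isomorphism. Now consider the commutative square
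\[
\begin{array}{ccc}
NG^\delta&\longrightarrow&M^\delta\\
\downarrow&&\downarrow\\
NG&\longrightarrow&M .
\end{array}
\]
The top map is a homology isomorphism by Corollary~\ref{gamma}. The right one is a homology isomorphism by Key Lemma~\ref{key}(i) and Proposition~\ref{flexible}. Hence so is the left one.
\end{proof}

\subsection{Continuous cochains}\label{regularization}
Let $H$ be a Lie group with finitely many components, and let $K$ be a compact subgroup. The invariant continuous functions on $(H/K)^{\bullet+1}$ compute $\Hc^\bullet(H)$, and the bounded ones compute $\Hcb^\bullet(H)$; see \cite{Guichardet} and \cite[Thm.~7.4.5]{MonodBook}.

Fix an equivariant family $(\nu_x)_{x\in H/K}$ of smooth, compactly supported probability measures on $H/K$. Averaging every variable against this family turns Borel cochains that are bounded on compact sets into smooth cochains. It turns bounded Borel cochains into cochains all of whose derivatives are bounded. Averaging is homotopic to the identity via
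\[
f\longmapsto\sum_m(-1)^m\int f(x_0,\dots,x_m,y_m,\dots,y_k)\,d\nu_{x_m}(y_m)\cdots d\nu_{x_k}(y_k).
\]
Hence $\Hc^\bullet(H)$ can also be computed with smooth cochains, or with Borel cochains that are bounded on compact sets. Likewise $\Hcb^\bullet(H)$ can be computed with bounded Borel cochains.

\begin{proof}[Proof of Theorem~\ref{thm:cont}]
By Corollary~\ref{gamma} and Key Lemma~\ref{key}(ii), the comparison map of $G^\delta$ is induced by the inclusion of bounded Borel cochains on $M$ into regular cochains on $M$. Let $k\leq q+1$. By Lemma~\ref{orbits}(ii), regular functions on $M_k$ are the same as $G_n$-invariant Borel functions on $(G_n/U_n)^{k+1}$ that are bounded on compact sets. This correspondence preserves boundedness and continuity in both directions. Since $U_n$ is compact, the discussion above yields the two isomorphisms. It also shows that every class has a representative that is continuous on $M_q$. Its pull-back under $\gamma$ is continuous on $G^{q+1}$.
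\end{proof}

\section{The comparison map in rank one}\label{sec:rankone}

In this section we prove Proposition~\ref{prop:rankone}. Let $X$ be the hyperbolic space of $G_n$, scaled to have curvature at most $-1$. By van Est's theorem, each continuous class is represented by integrating an invariant form over geodesic simplices \cite{Dupont}. There are no invariant $1$-forms, and geodesic simplices of any fixed dimension at least two have bounded volume \cite{IY}. So the comparison map is surjective. It is injective in degrees $0$ and $1$ for every group.

Fix $q\geq2$ and a class of degree $q$ in the kernel. By Subsection~\ref{regularization}, it is represented by a cocycle $c=\delta b$ on $X$, where $b$ and $c$ are smooth, alternating and invariant, and $c$ is bounded together with all its derivatives. By cocompactness, $b$ and its derivative are bounded on tuples of bounded diameter. We have to find a bounded invariant Borel primitive of $c$.

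A cochain is \emph{normalized} if it vanishes whenever two consecutive entries agree. For maps $\rho,\rho'\colon X\to X$ we set
\[
(P_{\rho,\rho'}f)(x_0,\dots,x_m)=\sum_i(-1)^if(\rho'x_0,\dots,\rho'x_i,\rho x_i,\dots,\rho x_m),
\]
so that $\delta P_{\rho,\rho'}+P_{\rho,\rho'}\delta=\rho^*-\rho'^*$. If $f$ is normalized, then so is $P_{\rho,\rho'}f$, and the latter vanishes on tuples on which $\rho$ and $\rho'$ agree. We write $\pi_Z$ for the nearest point projection onto a closed convex set $Z$. A \emph{line} is a complete unoriented geodesic.

\subsection{Weights}
We use the exponential convergence of geodesics in the following form.
\begin{itemize}
\item[$(*)$] If a segment of length $2s$ lies in the $r$-neighbourhood of a line, then its midpoint is at distance at most $2\sinh(r)e^{-s}$ from that line.
\end{itemize}

Let $\bl=(\ell_0,\dots,\ell_j)$ be a tuple of lines. A point is \emph{$r$-close} to $\bl$ if it is within distance $r$ of every $\ell_i$. On $\ell_0$ consider the convex function $\varphi=\max_id(\cdot,\ell_i)$ and the non-empty closed interval
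\[
I(\bl)=\{y\in\ell_0\mid\varphi(y)\leq1+\inf\varphi\}.
\]
The \emph{depth} and the \emph{weight} of $x\in X$ are
\[
\dep(x)=d\big(\pi_{\ell_0}x,\ \ell_0\smallsetminus I(\bl)\big),\qquad w(x;\bl)=e^{-\dep(x)/2}.
\]
The weight of a tuple of points is the largest weight of an entry. We have $I(\bl)=\ell_0$ exactly if all the lines coincide, and then $w=0$.

\begin{lem}\label{weights}
For every $r$ there is $C$ such that the following hold whenever $x$ is $r$-close to $\bl$.
\begin{enumerate}
\item[(i)] $d(x,I(\bl))\leq C$, and all points of $I(\bl)$ are $(2r+1)$-close to $\bl$.
\item[(ii)] $d(\pi_{\ell_0}x,\pi_{\ell_i}x)\leq Cw(x;\bl)$ for all $i$.
\item[(iii)] $w(x;\bl')\leq Cw(x;\bl)$ for every non-empty subtuple $\bl'$ of $\bl$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that the lines do not all coincide. All constants below depend only on $r$. Put $y=\pi_{\ell_0}x$ and $s=\dep(x)$.

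(i) Since $\varphi(y)\leq2r$, the interval $J=\{\varphi\leq2r+1\}$ contains $y$ and $I(\bl)$. By $(*)$ there is $s_0$ such that $\varphi\leq1$ at all points at distance at least $s_0$ from $\ell_0\smallsetminus J$. These points lie in $I(\bl)$. If there are none, then $J$ has length at most $2s_0$. In either case $d(y,I(\bl))\leq2s_0$.

(ii) The left side is at most $2r$, so we may assume that $s$ is large. By $(*)$, the segment of $\ell_0$ of radius $r+1$ about $y$ lies within $\varepsilon=Ce^{-s}<1/4$ of $\ell_i$. Put $y'=\pi_{\ell_i}x$ and $y''=\pi_{\ell_i}y$. The endpoints of the segment project to points of $\ell_i$ on opposite sides of $y''$, at distance more than $r$ from it. Since $d(y',y'')\leq r$, the point $y'$ lies between them. By convexity, $d(y',\ell_0)\leq\varepsilon$. Therefore
\[
d(x,y'')\leq d(x,y)+\varepsilon\leq d(x,y')+2\varepsilon .
\]
In non-positive curvature we have $d(y',y'')^2\leq d(x,y'')^2-d(x,y')^2$, and this is at most $4\varepsilon(r+\varepsilon)$. Thus $d(y,y')\leq Ce^{-s/2}$.

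(iii) Again we may assume that $s$ is large. Let $\ell'$ be the first line of $\bl'$. Project to $\ell'$ the two points of $\ell_0$ at distance $s$ from $y$. The projections are $(4r+2)$-close to $\bl$, and by convexity so is the segment between them. This segment extends at least $s-C$ to either side of $\pi_{\ell'}x$. By $(*)$, after removing end pieces of bounded length it is $1$-close to $\bl'$, hence contained in $I(\bl')$. So the depth of $x$ with respect to $\bl'$ is at least $s-C$, for a larger $C$.
\end{proof}

An \emph{$(m,j)$-cochain} is an invariant Borel function $f(x_0,\dots,x_m;\ell_0,\dots,\ell_j)$ of points and lines. We denote the coboundary in the points by $\delta$ and the coboundary in the lines by $\partial$. The two commute.

\begin{defn}
Consider the following bounds, required for each $r$ on all arguments whose points are $r$-close to their lines. A cochain $f$ is
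\begin{itemize}
\item \emph{tame} if $|f|\leq C(r)$;
\item \emph{small} if it is normalized in the points and $|f|\leq C(r)\,w$;
\item \emph{locally small} if it is normalized in the points and, for every $D$, we have $|f|\leq C(r,D)\,w$ when the set of points has diameter at most $D$.
\end{itemize}
\end{defn}

By Lemma~\ref{weights}(iii), $\partial$ preserves small cochains and locally small cochains.

\begin{lem}\label{contraction}
Let $f$ be a locally small $(m,j)$-cochain with $m,j\geq1$, and suppose that $\delta f$ is small. Then $f=u+\delta a$ with $u$ small and $a$ locally small.
\end{lem}

\begin{proof}
Fix $\bl$. If all its lines coincide, then $f(\cdot\,;\bl)=0$ and we put $u=a=0$. Otherwise, for integers $s\geq0$ let $I_s$ be the set of points of $I(\bl)$ of depth at least $s$. Let $\rho_s=\pi_{I_s}$ if $I_s\neq\emptyset$. If $I_s=\emptyset$, then $I(\bl)$ is bounded, and we let $\rho_s$ be the constant map to its midpoint. Put $\rho_{-1}=\id$ and
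\[
T=\sum_{s\geq0}P_{\rho_{s-1},\rho_s}.
\]

We estimate this series on a normalized cochain, at a tuple $x$ that is $r$-close to $\bl$, has diameter at most $D$, and has weight $e^{-t/2}$. For $s\geq1$ the maps $\rho_{s-1}$ and $\rho_s$ are at distance at most $1$. Together with Lemma~\ref{weights}(i), this shows that all tuples occurring in the series are $(2r+1)$-close to $\bl$ and have diameter at most $D+C(r)$. Moreover:
\begin{itemize}
\item The tuples in the term $s=0$ have weight $e^{-t/2}$.
\item For $1\leq s\leq t$ the term vanishes, since $\rho_{s-1}=\rho_s=\pi_{\ell_0}$ on $x$.
\item For $s>t$ the term vanishes if $I_{s-1}=\emptyset$. Otherwise its tuples have weight at most $e^{-(s-1)/2}$.
\end{itemize}
Summing a geometric series, we see that $T$ converges on locally small cochains. It preserves this class, and it preserves the class of small cochains. The construction is equivariant and Borel in $\bl$.

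Finally, $\rho_s^*f\to0$ pointwise. If $I(\bl)$ is bounded, this holds because $f$ is normalized and $m\geq1$. If it is unbounded, it holds because the weights tend to zero while diameters do not increase. Telescoping gives $f=T\delta f+\delta Tf$, and we take $u=T\delta f$ and $a=Tf$.
\end{proof}

\subsection{Primitives near lines}
A finite subset of $X$ is \emph{$r$-aligned} if it lies in the closed $r$-neighbourhood of a line. We will use the following observation twice.
\begin{itemize}
\item[$(**)$] An $r$-aligned set lies within $4r$ of the segment $[x,x']$ between any two of its points that realize its diameter.
\end{itemize}
Indeed, the projection of the set to the line lies within $2r$ of the segment between the projections of $x$ and $x'$, and that segment lies within $r$ of $[x,x']$.

\begin{prop}\label{beta}
The cocycle $c$ has an invariant alternating Borel primitive $\beta$ that is bounded on $r$-aligned tuples, for every $r$.
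\end{prop}

\begin{proof}
\emph{Step 1: One line.} The group $G_n$ is transitive on unit tangent vectors. So the restrictions of $b$ and $c$ to any line are the same $\mathrm{Isom}(\R)$-invariant cochains $b_\R$ and $c_\R$ on $\R$. Apply an $\mathrm{Isom}(\R)$-invariant mean to the first variable of $c_\R$. The result is an invariant alternating primitive $u_\R$ of $c_\R$, which is bounded together with all its derivatives. Then $b_\R-u_\R$ is a smooth invariant cocycle of positive degree. By van Est's theorem, $\Hc^\bullet(\mathrm{Isom}(\R))$ vanishes in positive degrees. Hence $b_\R=u_\R+\delta a_\R$ with $a_\R$ smooth, invariant and alternating. Set
\[
u_0(\cdot\,;\ell)=\pi_\ell^*u_\R+P_{\id,\pi_\ell}c,\qquad a_0(\cdot\,;\ell)=\pi_\ell^*a_\R+P_{\id,\pi_\ell}b .
\]
Then $b=u_0+\delta a_0$, and $u_0$ is bounded.

We claim that $\partial u_0$ is small and $\partial a_0$ is locally small. By Lemma~\ref{weights}(ii), the projections of an $r$-close tuple to $\ell_0$ and $\ell_1$ differ pointwise by at most $\varepsilon=C(r)w$. Their mutual distances thus differ by at most $2\varepsilon$. Identify each of the lines with $\R$, using the indices of the two extreme points of the first projection to fix the origin and the direction. The two tuples of real numbers then differ by at most $4\varepsilon$. The claim follows, since $u_\R$ and $c$ are Lipschitz, while $a_\R$ and $b$ are Lipschitz on tuples of bounded diameter.

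\emph{Step 2: Several lines.} We define $(q-1-j,j)$-cochains $f_j=\partial a_{j-1}$ recursively for $1\leq j\leq q-1$, in such a way that $f_j$ is locally small and $\delta f_j=-\partial u_{j-1}$ is small. For $j=1$ this holds by Step~1, since $\partial b=0$. If it holds for some $j<q-1$, write $f_j=u_j+\delta a_j$ by Lemma~\ref{contraction}. Since $\partial f_j=0$, it then holds for $j+1$. The last cochain $f_{q-1}$ depends on a single point, so it is small, and we put $u_{q-1}=f_{q-1}$. We have obtained tame cochains with
\[
\delta u_0=c,\qquad\delta u_j=-\partial u_{j-1}\quad(1\leq j\leq q-1),\qquad\partial u_{q-1}=0 .
\]

\emph{Step 3: Removing the lines.} We attach to each tuple of points $x$ a probability measure $\mu_x$ on the space of lines. If all entries coincide, it is the rotation-invariant measure on the lines through that point. Otherwise it is the Dirac mass at the line through the lexicographically first pair of entries that realizes the diameter. For $j\geq1$ put
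\[
Sf(x;\ell_1,\dots,\ell_j)=\int f(x;\ell,\ell_1,\dots,\ell_j)\,d\mu_x(\ell).
\]
By $(**)$, $S$ preserves tameness. If $\partial f=0$, then $\partial Sf=f$. Define
\[
v_{q-1}=u_{q-1},\qquad v_{j-1}=u_{j-1}+\delta Sv_j .
\]
These cochains are tame, and $\delta v_j=\delta u_j$. Descending induction gives
\[
\partial v_{j-1}=\partial u_{j-1}+\delta v_j=0 .
\]
So $v_0$ does not depend on its line, and $\delta v_0=c$. Its alternation is the required $\beta$.
\end{proof}

\subsection{From aligned tuples to all tuples}
For a finite set $Z\subset X$, let $\cA_r(Z)$ be the simplicial complex of its $r$-aligned subsets, and put
\[
Z^+=\{\pi_{[x,y]}z\mid x,y,z\in Z\}\supset Z .
\]

\begin{lem}\label{tree}
For all $N$ and $r$ there is $r'\geq r$ such that the inclusion $\cA_r(Z)\to\cA_{r'}(Z^+)$ is null-homotopic whenever $1\leq|Z|\leq N$.
\end{lem}

\begin{proof}
Here ``bounded'' means bounded in terms of $N$ and $r$. In $X$ and in trees, the distance from $z$ to $[x,y]$ agrees with $\frac12(d(x,z)+d(z,y)-d(x,y))$ up to a universal constant. So maps that change distances by a bounded amount preserve, and reflect, the property of being at bounded distance from such a segment.

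Fix $o\in Z$ and let $Y=\bigcup_{x\in Z}[o,x]$. Gromov's tree approximation \cite[Ch.~2, Thm.~12]{GH} gives a map $f$ from $Y$ onto a finite metric tree $T$ that is isometric on each $[o,x]$ and changes distances by a bounded amount. Take as vertices of $T$ the points of $f(Z)$ and the branch points. There are at most $2N$ of them. Each is the median of $f(o),f(x),f(y)$ for some $x,y\in Z$, so it lies at bounded distance from $f(\pi_{[o,x]}y)$.

By $(**)$ there is a bounded $\rho$ such that the image of each simplex of $\cA_r(Z)$ lies within $\rho$ of an arc between two vertices. Collapse all edges of $T$ of length at most $\rho$. We obtain a tree $T'$ and a map $f'\colon Y\to T'$ that still changes distances by a bounded amount. Let $\cA(T')$ be the complex of those sets of vertices that lie on an arc of $T'$. By the choice of $\rho$, the map $f'$ induces a simplicial map $\cA_r(Z)\to\cA(T')$.

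For each vertex $v$ of $T'$ choose $g(v)\in Z^+\cap Y$ with $f'(g(v))$ at bounded distance from $v$. By the first paragraph, there is a bounded $r'$ such that $g(\tau)\cup(Z\cap f'^{-1}(\tau))$ is $r'$-aligned for every simplex $\tau$ of $\cA(T')$. Hence $g\colon\cA(T')\to\cA_{r'}(Z^+)$ is simplicial, and $gf'$ is contiguous to the inclusion.

It remains to see that $\cA(T')$ is contractible. If $v$ is a leaf with neighbour $v'$, then every simplex that contains $v$ remains a simplex when $v'$ is added. So $v$ can be removed without changing the homotopy type, and we conclude by induction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rankone}]
Consider real oriented chains of the full simplex on the set $X$, with boundary $d$. For a finite set $\sigma$, let $\sigma^{(k)}$ be the result of applying $Z\mapsto Z^+$ to it $k$ times. We define numbers $r_k$ and, for each oriented $k$-simplex $\sigma$, a $k$-chain $\Pi\sigma$ in $\cA_{r_k}(\sigma^{(k)})$ and a $(k+1)$-chain $\Theta\sigma$ in the full simplex on $\sigma^{(k)}$.

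For $k=0$ let $r_0=0$, $\Pi=\id$ and $\Theta=0$. For $k\geq1$ let $\Pi\sigma$ and $\Theta\sigma$ be the unique chains of least $\ell^2$-norm in the indicated complexes with
\[
d\,\Pi\sigma=\Pi\,d\sigma,\qquad d\,\Theta\sigma=\sigma-\Pi\sigma-\Theta\,d\sigma .
\]
The right side of the first equation is a reduced cycle in $\cA_{r_{k-1}}(\sigma^{(k-1)})$. By Lemma~\ref{tree}, the equation is solvable for some $r_k$ independent of $\sigma$. The right side of the second equation is a cycle in a simplex, so this equation is solvable too.

The operators $\Pi$ and $\Theta$ are equivariant by uniqueness. The points of $\sigma^{(k)}$ are continuous functions of the vertices of $\sigma$. The coefficients of $\Pi\sigma$ and $\Theta\sigma$ depend only on which of these points coincide and on which subsets are $r_i$-aligned for $i\leq k$. These are finitely many Borel conditions. So in each degree $\Pi$ and $\Theta$ are Borel and bounded for the $\ell^1$-norm.

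With $\beta$ as in Proposition~\ref{beta}, the $(q-1)$-cochain $\beta'=\beta\circ\Pi+c\circ\Theta$ is therefore invariant, Borel and bounded. For every $q$-simplex $\sigma$ we have
\[
\delta\beta'(\sigma)=\beta(d\,\Pi\sigma)+c(\Theta\,d\sigma)=c(\Pi\sigma)+c(\sigma-\Pi\sigma-d\,\Theta\sigma)=c(\sigma).
\]
Hence $c$ is trivial in $\Hcb^q(G_n)$. This proves the proposition, and with it Theorem~\ref{thm:bounded}.
\end{proof}

\appendix

\section{Bounded acyclicity of the unitary group}\label{app}

The argument below combines the flags of de la Harpe--McDuff \cite{HM} with the use of posets of sequences by Fournier-Facio--Monod--Nariman \cite{FMN}. We need the following result \cite[Thm.~1.3]{CFLM}: a group $\Lambda$ is boundedly acyclic if for every finitely generated $\Lambda_0<\Lambda$ there is $t\in\Lambda$ with $[\Lambda_0,t^i\Lambda_0t^{-i}]=1$ for all $i\geq1$.

We also recall a consequence of the Hahn--Banach theorem. A non-empty semi-simplicial set is boundedly acyclic if there are constants $C_k$ such that every reduced real $k$-cycle $z$ bounds a chain of $\ell^1$-norm at most $C_k\|z\|_1$.

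\begin{prop}\label{unitary}
For $\K\in\{\R,\mathbb C,\mathbb H\}$, the group $U_\infty^\delta$ is boundedly acyclic.
\end{prop}

\begin{proof}
Write $\cH=\cH_\infty$. Let $\mathcal M$ be the monoid of sequences $\phi=(\phi_j)_{j\geq1}$ of linear isometric embeddings $\cH\to\cH$, modulo equality for large $j$. Let $\mathcal E\subset\mathcal M$ consist of the classes of sequences with mutually orthogonal images. For $\psi,\phi\in\mathcal E$ write $\psi\leq\phi$ if $\psi_j\cH\subset\phi_j\cH$ for large $j$. Equivalently, $\psi=\phi\mu$ for a unique $\mu\in\mathcal M$. Let $Y$ be the nerve of this preorder.

After the first term of a sequence in $\mathcal E$ is discarded, the span of the remaining images has infinite-dimensional complement. Hence $U_\infty$ acts transitively on $\mathcal E$, and $U_\infty\backslash Y$ is the nerve of $\mathcal M$. The stabilizer of a simplex is that of its largest vertex. By Lemma~\ref{quillen}(ii), it suffices to prove the following three claims.

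\emph{The stabilizer $\Lambda$ of $\phi\in\mathcal E$ is boundedly acyclic.} A finitely generated subgroup $\Lambda_0$ is trivial on $\bigoplus_{j\geq m}\phi_j\cH$ for some $m\geq2$. Let $S$ be the orthogonal complement of this space, and identify $S\oplus\phi_m\cH$ with $\ell^2(\Z;S)$ so that $S$ is the summand of index zero. The shift of this space, extended by the identity, is an element $t\in\Lambda$. The groups $t^i\Lambda_0t^{-i}$ are supported on mutually orthogonal subspaces, so the result quoted above applies.

\emph{$Y$ is boundedly acyclic.} Let $Q\subset\mathcal E$ be finite and non-empty, and choose representatives. There are mutually orthogonal, closed, infinite-dimensional subspaces $S_{\psi,j}\subset\psi_j\cH$ for $\psi\in Q$ and $j\geq1$. To find them, choose orthonormal vectors one at a time, visiting each pair $(\psi,j)$ infinitely often. For $\phi\in Q$ choose $f(\phi)\in\mathcal E$ with images $\bigoplus_{\psi\in Q,\,\psi\leq\phi}S_{\psi,j}$, and choose $\omega\in\mathcal E$ with images $\bigoplus_{\psi\in Q}S_{\psi,j}$. Then $f$ is monotone, and $\phi\geq f(\phi)\leq\omega$. So two prisms contract the nerve of $Q$ inside $Y$. This fills every reduced cycle, with a constant that depends only on its degree.

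\emph{The nerve of $\mathcal M$ is boundedly acyclic.} Choose isometric embeddings $s_1,s_2$ with $\cH=s_1\cH\oplus s_2\cH$ orthogonally. The formula $\Phi(\mu)=s_1\mu s_1^*+s_2s_2^*$ defines an endomorphism of $\mathcal M$, and
\[
\Phi(\mu)s_1=s_1\mu,\qquad\Phi(\mu)s_2=s_2 .
\]
Thus $s_1$ and $s_2$ are natural transformations to $\Phi$ from the identity and from the trivial endomorphism. Again two prisms contract the nerve.
\end{proof}

\end{document}
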